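\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Pw}{\mathscr P_2}
\newcommand{\X}{\mathfrak X}
\newcommand{\Xc}{\mathscr X}
\newcommand{\Cyl}{\mathcal{FC}^\infty}
\newcommand{\grad}{\boldsymbol\nabla}
\newcommand{\D}{\mathbf D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sca}[2]{\langle #1\,|\,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
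\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ese}[thm]{Example}

\title{A sharp Rademacher theorem and its converse\\
on $L^2$-Wasserstein spaces over\\ closed Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\PP$ be an arbitrary Borel probability measure on the $L^2$-Wasserstein
space of a closed Riemannian manifold. We construct a field $V$ of closed spaces
of directions such that every $W_2$-Lipschitz function is $\PP$-a.e.\
differentiable along $V$, while some $W_2$-Lipschitz function is $\PP$-a.e.\
differentiable in no other direction. We deduce that Rademacher's theorem holds
for $\PP$ if and only if $\PP$ is absolutely continuous with respect to a measure
for which the Wasserstein gradient is closable. In particular, closability alone
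implies the differentiability theorem of Dello Schiavo.
\end{abstract}

\tableofcontents

\section{Introduction}

We study Lipschitz functions on the Wasserstein space $\Pw=(\Pw(M),W_2)$ of a
closed Riemannian manifold $M$. This space has tangent vectors and a gradient,
but no distinguished volume. A Rademacher theorem on $\Pw$ is therefore a
statement about a chosen reference measure $\PP$, and the problem is to decide
which measures are admissible.

L.~Dello Schiavo~\cite[Thm.~2.10]{DS20} gave sufficient conditions, following the
work of M.~R\"ockner and A.~Schied~\cite{RS99} on configuration spaces. If $\PP$
is atomless and satisfies an integration-by-parts formula, then Lipschitz
functions belong to a Dirichlet space. If optimal maps on $M$ between smooth
positive densities are smooth, they belong to the closure $\mathscr F_0$ of the
cylinder functions. If $\PP$ is also quasi-invariant under all smooth flows, with
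a lower bound on the densities, they are differentiable at $\PP$-a.e.\ point.
The last assertion was used by P.~Emami and B.~Pass~\cite{EP24} in the Monge
problem on $\Pw$.

The Sobolev part of this result has since been extended. M.~Fornasier,
G.~Savar\'e and G.~E.~Sodini~\cite{FSS23} proved that cylinder functions are
dense in energy in the metric Sobolev space of $(\Pw,\PP)$ for every $\PP$, which
removes the assumption on $M$. Their gradient is defined by relaxation rather
than by pointwise difference quotients. For pointwise results in related
settings, see~\cite{PS25,BPS25} on convex functions on the Wasserstein space of a
Hilbert space, and the recent work of L.~Ambrosio, L.~Gennaioli, G.~Savar\'e and
A.~Shaposhnikov~\cite{AGSS26}, who prove both closability and Rademacher's
theorem for non-degenerate log-concave measures on Banach spaces.

Here we solve the pointwise problem on $\Pw$ for every $\PP$. We determine the
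directions in which Lipschitz functions are $\PP$-a.e.\ differentiable, and we
compute the upper and lower derivatives of a typical Lipschitz function in all
other directions (Thm.~\ref{t:main}). We then characterize the measures for which
no direction is missing: they are the measures absolutely continuous with
respect to one with closable gradient (Thm.~\ref{t:char}).

The model for these statements is finite-dimensional. On $\R^d$, G.~Alberti and
A.~Marchese~\cite{AM16} identified the directions of differentiability with the
\emph{decomposability bundle} of the measure, and G.~De~Philippis and
F.~Rindler~\cite{DPR16} showed that Rademacher's theorem forces absolute
continuity. The relation of that bundle to closability is studied
in~\cite{DLP20,ABM25}; see also~\cite{AAB26} for an approach through the
Monge--Kantorovich distance. On metric measure spaces, differentiation along
fragments of curves was developed in~\cite{Bat15,Sch16,BES24}. Our setting has
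infinite-dimensional tangent spaces and no translations, and we differentiate
along prescribed curves, which need not carry any part of $\PP$. To our knowledge
Theorems~\ref{t:main} and~\ref{t:char} are new for every $M$.

\paragraph{Outline of the paper}
The results are stated and compared with~\cite{DS20} in Section~\ref{s:main}.
Section~\ref{s:prelim} contains what we need about curves and sections. The
proofs occupy Section~\ref{s:proof}, which ends with the identification of the
intrinsic distance. Examples are in Section~\ref{s:examples}, and an
approximation lemma is proved in Section~\ref{s:appendix}.

\section{A sharp Rademacher Theorem on \texorpdfstring{$\Pw$}{P2}}\label{s:main}

Throughout, $M$ is a smooth, closed, connected Riemannian manifold of positive
dimension, with distance $\mathsf d$. The Borel probability measures on $M$ with
the distance $W_2$ form a compact geodesic space $\Pw$. For $u\colon\Pw\to\R$ we
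write $\Lip[u]$ for the Lipschitz constant and
$|\mathrm Du|(\mu):=\limsup_{\nu\to\mu}|u(\nu)-u(\mu)|/W_2(\mu,\nu)$ for the
slope.

\paragraph{Directions and derivatives}
Let $\X^\infty$ be the space of smooth vector fields on $M$. For $\mu\in\Pw$, let
$\X_\mu$ be the Hilbert space of $\mu$-square-integrable vector fields, with
scalar product $\sca\cdot\cdot_\mu$, and let $T_\mu$ be the closure in $\X_\mu$
of $\{\nabla f:f\in C^\infty(M)\}$. We drop the subscript $\mu$ from norms and
scalar products when the base point is clear. For $v\in\X_\mu$ set
\[
\mu^v_t:=\bigl(x\mapsto\exp_x(tv_x)\bigr)_\sharp\mu,\qquad
\partial_vu(\mu):=\lim_{t\to0}\frac{u(\mu^v_t)-u(\mu)}t ,
\]
whenever the two-sided limit exists. The upper and lower limits of the same
quotient as $t\downarrow0$ are denoted by $\overline\partial_vu(\mu)$ and
$\underline\partial_vu(\mu)$.

A curve $(\mu_t)$ with $\mu_0=\mu$ \emph{has velocity} $v$ if
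$W_2(\mu_t,\mu^v_t)=o(t)$ as $t\to0$. If $u$ is Lipschitz, any such curve may
replace $\mu^v_t$ in these definitions. For $w\in\X^\infty$, let $\psi^{w,t}$ be
the flow of $w$ and $\Psi^{w,t}:=\psi^{w,t}_\sharp$. The curve
$t\mapsto\Psi^{w,t}\mu$ has velocity $w$ (Lem.~\ref{l:vel}), so that $\partial_w$
is the directional derivative of~\cite{DS20}.

Put $f^\star(\mu):=\int f\dd\mu$. The algebra $\Cyl$ of \emph{cylinder functions}
consists of the functions $u=F(f_1^\star,\dots,f_k^\star)$ with
$F\in C^\infty(\R^k)$ and $f_i\in C^\infty(M)$. They satisfy
$\partial_vu(\mu)=\sca{\grad u(\mu)}v_\mu$ for all $\mu$ and $v$, where
\[
\grad u(\mu):=\sum_{i=1}^k
(\partial_iF)\bigl(f_1^\star(\mu),\dots,f_k^\star(\mu)\bigr)\nabla f_i\in T_\mu .
\]

\paragraph{Sections}
\emph{Measurable} will mean universally measurable. A section
$\mu\mapsto\xi(\mu)\in\X_\mu$ is measurable if $\mu\mapsto\sca{\xi(\mu)}w_\mu$ is
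measurable for each $w\in\X^\infty$. A field of closed subspaces
$V(\mu)\subset\X_\mu$ is measurable if the orthogonal projection
$\mu\mapsto\pr_{V(\mu)}w$ is a measurable section for each $w\in\X^\infty$. Given
a finite Borel measure $\PP$ on $\Pw$, we denote by $H_\PP$ the Hilbert space of
$\PP$-classes of measurable sections with
\[
\xi(\mu)\in T_\mu\ \text{ for all }\mu,\qquad
\norm\xi_{H_\PP}^2:=\int\norm{\xi(\mu)}_\mu^2\dd\PP(\mu)<\infty .
\]

\begin{defs}[Closable measures]
A Borel probability measure $\PP$ on $\Pw$ is \emph{closable} if $u_n\in\Cyl$,
$u_n\to0$ in $L^2(\PP)$ and $\grad u_n\to\xi$ in $H_\PP$ imply $\xi=0$. In this
case $\mathscr F_0\subset L^2(\PP)$ is the domain of the closure of $\grad$, that
is, of the closure of the form $\mathcal E(u):=\norm{\grad u}^2_{H_\PP}$.
\end{defs}

\begin{defs}[Rademacher property]
We say that $\PP$ has the \emph{Rademacher property} if for every Lipschitz $u$
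and $\PP$-a.e.\ $\mu$ the derivative $\partial_vu(\mu)$ exists for all
$v\in\X_\mu$ and is a bounded linear function of $v$.
\end{defs}

\begin{thm}\label{t:main}
Let $\PP$ be any Borel probability measure on $\Pw$. There is a measurable field
of closed subspaces $V(\mu)$, with $T_\mu^\perp\subset V(\mu)\subset\X_\mu$, such
that the following hold.
\begin{enumerate}[(1)]
\item \emph{(Differentiability)} For each Lipschitz $u\colon\Pw\to\R$ there is a
unique $\D u\in H_\PP$ such that, for $\PP$-a.e.\ $\mu$, one has
$\D u(\mu)\in V(\mu)$ and
\begin{equation}\label{e:diff}
\partial_vu(\mu)=\sca{\D u(\mu)}v_\mu\qquad\text{for all }v\in V(\mu).
\end{equation}
Moreover $\norm{\D u(\mu)}_\mu\le|\mathrm Du|(\mu)$ for $\PP$-a.e.\ $\mu$.

\item \emph{(Sharpness)} There is a $1$-Lipschitz $u$ such that, for $\PP$-a.e.\
$\mu$, one has $\norm{\D u(\mu)}_\mu<1$ and, for all $v\in\X_\mu$,
\begin{equation}\label{e:dini}
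\begin{aligned}
\overline\partial_vu(\mu)&=\sca{\D u(\mu)}v_\mu
 +\sqrt{1-\norm{\D u(\mu)}_\mu^2}\;\dist\bigl(v,V(\mu)\bigr),\\
\underline\partial_vu(\mu)&=\sca{\D u(\mu)}v_\mu
 -\sqrt{1-\norm{\D u(\mu)}_\mu^2}\;\dist\bigl(v,V(\mu)\bigr).
\end{aligned}
\end{equation}
Such functions are residual in the space $\mathscr L$ of $1$-Lipschitz functions
with the complete metric $\norm{u-u'}_\infty+\norm{\D u-\D u'}_{H_\PP}$.

\item \emph{(Approximation)} The closure in $C(\Pw)\times H_\PP$ of
$\{(u,\grad u):u\in\Cyl,\ \Lip[u]\le1\}$ is the set of pairs $(u,\xi)$ such that
\begin{equation}\label{e:graph}
\Lip[u]\le1,\qquad \norm{\xi(\mu)}_\mu\le1\quad\text{and}\quad
\pr_{V(\mu)}\xi(\mu)=\D u(\mu)\quad\text{for $\PP$-a.e.\ }\mu .
\end{equation}
\end{enumerate}
\end{thm}

For the function in (2), the set of directions of differentiability at
$\PP$-a.e.\ $\mu$ is exactly $V(\mu)$. Hence (1) and (2) determine $V$ up to a
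$\PP$-null set.

\begin{thm}\label{t:char}
For a Borel probability measure $\PP$ on $\Pw$ the following are equivalent:
\begin{enumerate}[(a)]
\item $\PP$ has the Rademacher property;
\item for each Lipschitz $u$ and each $f\in C^\infty(M)$, one has
$\overline\partial_{\nabla f}u=\underline\partial_{\nabla f}u$ $\PP$-a.e.;
\item $V(\mu)=\X_\mu$ for $\PP$-a.e.\ $\mu$;
\item if $u_n\in\Cyl$, $\sup_n\Lip[u_n]<\infty$, $u_n\to0$ uniformly and
$\grad u_n\to\xi$ in $H_\PP$, then $\xi=0$;
\item $\PP\ll\QQ$ for some closable probability measure $\QQ$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:closable}
Let $\PP$ be closable and $u$ be Lipschitz. Then $u\in\mathscr F_0$, its closed
gradient is $\D u$, and there is a set $\Omega^u$ of full measure on which
$\norm{\D u}\le|\mathrm Du|$ and
\[
\lim_{t\to0}\frac{u\circ\Psi^{w,t}-u}t=\sca{\D u}w
\qquad\text{for all }w\in\X^\infty .
\]
The limit also holds in $L^p(\PP)$ for every $p<\infty$.
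\end{cor}

Some comments are in order.

\begin{rem}[On the assumptions of~\cite{DS20}]\label{r:compare}
Corollary~\ref{c:closable} is the full conclusion of~\cite[Thm.~2.10(3)]{DS20}.
There it is obtained from the absence of atoms, the smoothness of optimal maps on
$M$, and the following two conditions.
\begin{itemize}[leftmargin=3.5em]
\item[(IP)] For $g\in\Cyl$ and $w\in\X^\infty$ there is $\grad_w^*g\in L^2(\PP)$
with $\int g\,\partial_wu\dd\PP=\int u\,\grad^*_wg\dd\PP$ for all $u\in\Cyl$.
\item[(QI)] For $w\in\X^\infty$, the measures $\Psi^{w,t}_\sharp\PP$ are
equivalent to $\PP$, with jointly measurable densities $R^w_t$. For $\PP$-a.e.\
$\mu$, the function $t\mapsto R^w_t(\mu)$ has positive essential infimum on
bounded intervals.
\end{itemize}
Condition (IP) implies closability, by testing against the sections $g\,w$. So
the other three hypotheses can be dropped and (IP) can be weakened. The
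membership $u\in\mathscr F_0$ also follows from~\cite{FSS23}; the new part of the
corollary is the pointwise one. As in~\cite{DS20}, the differential is a bounded
linear functional, and no uniformity of the limit in the direction is asserted.
\end{rem}

\begin{rem}[On the converse]
There are mutually singular measures with full support and the Rademacher
property, by~\cite[\S5]{DS20} or Example~\ref{x:random}. The equivalence of (a)
and (e) shows that the theorem of~\cite{DPR16} nevertheless has a counterpart on
$\Pw$, in which the class of closable measures takes the place of the Lebesgue
measure. One cannot always choose $\QQ=\PP$, see Example~\ref{x:dirac}.
\end{rem}

\section{Preliminaries}\label{s:prelim}

\paragraph{Notation}
We fix a countable set $\Xc\subset\X^\infty$ which is dense for the uniform norm,
hence dense in every $\X_\mu$. We denote by $\Gamma$ the compact space of
$1$-Lipschitz curves $\gamma\colon[0,1]\to\Pw$ with the uniform distance. A
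\emph{plan} is a Borel probability measure $\pi$ on $\Gamma$, and $\QQ_\pi$ is
the image of $\pi\otimes\mathrm dt$ under $(\gamma,t)\mapsto\gamma_t$.

\subsection{Curves of measures}

\begin{prop}[{\cite[Thm.~2.29]{AG13}}]\label{p:ce}
Every $L$-Lipschitz curve $(\mu_t)$ in $\Pw$ is a distributional solution of
\begin{equation}\label{e:ce}
\partial_t\mu_t+\operatorname{div}(v_t\mu_t)=0
\end{equation}
for a Borel family of vector fields with $\norm{v_t}_{\mu_t}\le L$ for a.e.\ $t$.
Conversely, a continuous solution of~\eqref{e:ce} with $\norm{v_t}_{\mu_t}$
integrable satisfies $W_2(\mu_s,\mu_t)\le\int_s^t\norm{v_r}_{\mu_r}\dd r$ for
$s<t$.
\end{prop}

Part (iii) below is a variant of~\cite[Prop.~8.4.6]{AGS08} in which $v_t$ need
not belong to $T_{\mu_t}$.

\begin{lem}\label{l:vel}
Let $\mu\in\Pw$, $v,v'\in\X_\mu$ and $w,w'\in\X^\infty$.
\begin{enumerate}[(i)]
\item $W_2(\mu,\mu_t^v)\le|t|\norm v_\mu$ and
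$\limsup_{t\to0}W_2(\mu^v_t,\mu^{v'}_t)/|t|\le\norm{v-v'}_\mu$.
\item The map $\Psi^{w,t}$ is $e^{c|t|}$-Lipschitz for some $c=c(w)$, and the
curve $t\mapsto\Psi^{w',t}\Psi^{w,t}\mu$ has velocity $w+w'$.
\item If $(\mu_t,v_t)$ is a continuous solution of~\eqref{e:ce} with
$\norm{v_t}_{\mu_t}$ essentially bounded, then for a.e.\ $t$ the curve
$h\mapsto\mu_{t+h}$ has velocity $v_t$.
\item If $v\in T_\mu^\perp$, then $W_2(\mu,\mu_t^v)=o(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The quotient $\mathsf d(\exp_xtv_x,\exp_xtv'_x)/|t|$ is at most
$|v_x|+|v'_x|$ and tends to $|v_x-v'_x|$. Use the coupling induced by the two
maps and dominated convergence.

(ii) The map $\psi^{w,t}$ is $e^{c|t|}$-Lipschitz on $M$, hence so is
$\Psi^{w,t}$ on $\Pw$. The smooth curves $t\mapsto\psi^{w',t}\psi^{w,t}(x)$ and
$t\mapsto\exp_xt(w_x+w'_x)$ are tangent at $t=0$, and we conclude as in (i).

(iii) Fix $w\in\Xc$. Testing~\eqref{e:ce} with functions of the form
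$\zeta(s,\psi^{w,-s}(x))$ shows that $s\mapsto\Psi^{w,-s}\mu_{t+s}$ solves the
continuity equation with the field $(\psi^{w,-s})_*(v_{t+s}-w)$. By
Proposition~\ref{p:ce} and (ii),
\[
W_2(\mu_{t+h},\Psi^{w,h}\mu_t)\le e^{c|h|}W_2(\Psi^{w,-h}\mu_{t+h},\mu_t)
\le e^{2c|h|}\Bigl|\int_t^{t+h}\norm{v_s-w}_{\mu_s}\dd s\Bigr| .
\]
Let $t$ be a Lebesgue point of $s\mapsto\norm{v_s-w}_{\mu_s}$ for every
$w\in\Xc$. Together with (i) and (ii), the estimate gives
$\limsup_{h\to0}W_2\bigl(\mu_{t+h},(\mu_t)^{v_t}_h\bigr)/|h|
\le2\norm{v_t-w}_{\mu_t}$. The infimum of the right-hand side over $\Xc$ is zero.

(iv) The constant pair $(\mu,v)$ solves~\eqref{e:ce}, so (iii) applies.
\end{proof}

For a Lipschitz curve $\gamma$, let $\dot\gamma_t$ be the projection onto
$T_{\gamma_t}$ of a field $v_t$ as in Proposition~\ref{p:ce}. Then
$\norm{\dot\gamma_t}\le\Lip[\gamma]$ for a.e.\ $t$, and for each $u\in\Cyl$
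\begin{equation}\label{e:chain}
(u\circ\gamma)'(t)=\sca{\grad u(\gamma_t)}{\dot\gamma_t}
\qquad\text{for a.e.\ }t .
\end{equation}
Apply the Gram--Schmidt procedure in $\X_\mu$ to $(\nabla f_j)_j$, where
$(f_j)_j$ is $C^1$-dense in $C^\infty(M)$. This gives sections
$e_i=\sum_{j\le i}c_{ij}\nabla f_j$ with Borel coefficients, whose non-zero
values at $\mu$ form an orthonormal basis of $T_\mu$. The coordinates of
$\dot\gamma_t$ are $\sum_jc_{ij}(\gamma_t)(f_j^\star\circ\gamma)'(t)$. Therefore
$\dot\gamma$ does not depend on the choice of $v$, and
$\sca{\xi(\gamma_t)}{\dot\gamma_t}$ may be taken jointly measurable in
$(\gamma,t)\in\Gamma\times[0,1]$ for every measurable section $\xi$.

\subsection{Lipschitz functions and elementary sections}

Formula~\eqref{e:chain} along geodesics and Lemma~\ref{l:vel}(i) give
\begin{equation}\label{e:lipcyl}
\Lip[u]=\sup_\mu\norm{\grad u(\mu)}_\mu,\qquad u\in\Cyl .
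\end{equation}
The next lemma is proved in Section~\ref{s:appendix}.

\begin{lem}\label{l:unif}
Every $L$-Lipschitz function on $\Pw$ is a uniform limit of $L$-Lipschitz
cylinder functions.
\end{lem}

Let $\mathcal A$ be the space of finite sums $\omega=\sum_ja_j\nabla f_j$ with
$a_j\in C(\Pw)$ and $f_j\in C^\infty(M)$. Let $\mathcal A_1$ be the convex subset
defined by $\sup_\mu\norm{\omega(\mu)}_\mu\le1$. For a Lipschitz curve $\gamma$ on
a compact interval, set
\[
\int_\gamma\omega:=\int\sca{\omega(\gamma_t)}{\dot\gamma_t}\dd t
=\sum_j\int a_j(\gamma_t)\,(f_j^\star\circ\gamma)'(t)\dd t .
\]
This is a continuous function of $\gamma\in\Gamma$. Indeed, along a convergent
sequence in $\Gamma$, the first factor converges uniformly and the second one
weakly* in $L^\infty(0,1)$.

\begin{lem}\label{l:dense}
Let $\QQ$ be a finite Borel measure on $\Pw$. Then $\mathcal A$ is dense in
$H_\QQ$, and $H_\QQ$ is separable. Every $\xi\in H_\QQ$ with $\norm\xi\le1$ a.e.\
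is a limit of elements of $\mathcal A_1$.
\end{lem}

\begin{proof}
If $\xi\perp\mathcal A$, then $\sca\xi{\nabla f}=0$ a.e.\ for all $f$ in a
countable $C^1$-dense set, so $\xi=0$. Separability follows from that of
$C(\Pw)$. If $\omega\in\mathcal A$, then
$\omega/\max(1,\norm\omega)\in\mathcal A_1$, and this replacement does not
increase the pointwise distance from a vector in the unit ball.
\end{proof}

\section{Proof of the main results}\label{s:proof}

The argument has three parts, which we describe together with their sources.

\paragraph{Differentiability without a measure}
In \S\ref{ss:point} we attach to one Lipschitz function a linear space of good
directions at \emph{every} point, containing almost all velocities of every
Lipschitz curve. Linearity comes from differentiating countably many auxiliary
distance functions. This is a form of the porosity argument of D.~Preiss and
L.~Zaj\'\i\v cek~\cite{PZ01}; cf.\ also~\cite{AM16} and~\cite[App.~B]{AGSS26}.

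\paragraph{Duality between curves and gradients}
As in~\cite{AM16}, the field $V$ is defined through measures on curves
(\S\ref{ss:bundle}). A Hahn--Banach argument in $C(\Gamma)$ shows that sections
orthogonal to $V$ are close to almost exact ones. We integrate these by an
infimum over curves (\S\ref{ss:exact}), a device used by J.~Cheeger~\cite{Che99}
and in the width functions of~\cite{AM16,Bat15,Sch16}. This proves
Theorem~\ref{t:main}(3). Part (2) follows by Baire's theorem, which is also the
tool used for non-differentiability in~\cite{AM16}.

\paragraph{Construction of a closable measure}
If $V$ is the whole tangent space, a single plan detects all directions. In
\S\ref{ss:char} we perturb its curves at random where they leave a compact set
seen by $\PP$. The perturbed curves sweep out the measure $\QQ$.

\subsection{On the differentiability of a single Lipschitz function}
\label{ss:point}

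\begin{prop}\label{p:point}
Let $u$ be Lipschitz. There are a measurable field of closed subspaces
$S(\mu)\supset T_\mu^\perp$ and a measurable section $G(\mu)\in S(\mu)\cap T_\mu$
such that:
\begin{enumerate}[(i)]
\item for every $\mu$ one has $\norm{G(\mu)}\le|\mathrm Du|(\mu)$ and
$\partial_vu(\mu)=\sca{G(\mu)}v$ for all $v\in S(\mu)$;
\item for every Lipschitz curve $\gamma$ and a.e.\ $t$ one has
$\dot\gamma_t\in S(\gamma_t)$ and
$(u\circ\gamma)'(t)=\sca{G(\gamma_t)}{\dot\gamma_t}$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $\Lip[u]\le1$. For a $1$-Lipschitz $h$, for $w\in\Xc$ and for
rational numbers $a$, $\eps>0$, $\delta>0$, let
\[
E(h,w,a,\eps,\delta):=\bigl\{\nu:\ |h(\Psi^{w,t}\nu)-h(\nu)-at|\le\eps|t|
\ \text{ whenever }|t|\le\delta\bigr\}.
\]
Let $\mathscr U$ be the smallest family that contains $u$ and, together with $h$,
the distance functions from all non-empty sets of this form. It is a countable
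family of $1$-Lipschitz functions. Define
\[
S(\mu):=\{v\in\X_\mu:\ \partial_vh(\mu)\text{ exists for every }h\in\mathscr U\}.
\]
This set is stable under multiplication by scalars, and it is closed by
Lemma~\ref{l:vel}(i). By Lemma~\ref{l:vel}(iv) it contains $T_\mu^\perp$, where
all the derivatives vanish.

\emph{Step 1: additivity.}
Fix $v,v'\in S(\mu)$, $h\in\mathscr U$ and a rational $\eps>0$. Choose
$w,w'\in\Xc$ and a rational $a$ with
\[
\norm{w-v}_\mu<\eps,\qquad\norm{w'-v'}_\mu<\eps,\qquad
|a-\partial_{v'}h(\mu)|<\eps .
\]
By Lemma~\ref{l:vel}, $\mu$ belongs to $E:=E(h,w',a,2\eps,\delta)$ for some
rational $\delta>0$. The function $\rho:=\dist(\cdot,E)$ is in $\mathscr U$ and
has a minimum at $\mu$. Its two-sided derivative $\partial_v\rho(\mu)$ exists, and
is therefore zero. Thus for small $t\ne0$ there is $\nu_t\in E$ with
$W_2(\nu_t,\Psi^{w,t}\mu)\le\eps|t|$. By Lemma~\ref{l:vel} and the definition of
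$E$, for small $t\neq0$,
\begin{align*}
|h(\mu_t^{v+v'})-h(\Psi^{w',t}\Psi^{w,t}\mu)|&\le2\eps|t|,\\
|h(\Psi^{w',t}\Psi^{w,t}\mu)-h(\Psi^{w',t}\nu_t)|&\le2\eps|t|,\\
|h(\Psi^{w',t}\nu_t)-h(\nu_t)-t\,\partial_{v'}h(\mu)|&\le3\eps|t|,\\
|h(\nu_t)-h(\mu)-t\,\partial_vh(\mu)|&\le2\eps|t| .
\end{align*}
Adding up and using that $\eps$ is arbitrary, we find
$\partial_{v+v'}h(\mu)=\partial_vh(\mu)+\partial_{v'}h(\mu)$.

So $S(\mu)$ is a closed subspace, and $v\mapsto\partial_vu(\mu)$ is linear on it.
This functional has norm at most $|\mathrm Du|(\mu)$ by Lemma~\ref{l:vel}(i) and
vanishes on $T_\mu^\perp$. Its Riesz representative $G(\mu)$ satisfies (i).

\emph{Step 2: curves.}
Let $v_t$ be given by Proposition~\ref{p:ce} for $\gamma$. For a.e.\ $t$, the
countably many functions $h\circ\gamma$, $h\in\mathscr U$, are differentiable at
$t$, and $\gamma_{t+\cdot}$ has velocity $v_t$. For such $t$ we have
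$v_t\in S(\gamma_t)$ and $(u\circ\gamma)'(t)=\sca{G(\gamma_t)}{v_t}$. Since
$v_t-\dot\gamma_t\in T_{\gamma_t}^\perp$, (ii) follows.

\emph{Step 3: measurability.}
The Gram--Schmidt procedure applied to $\Xc$ identifies
$\{(\mu,v):v\in\X_\mu\}$ with a Borel subset of $\Pw\times\ell^2$, on which
$\norm{v-w}_\mu$ is Borel for each $w\in\X^\infty$. For $h\in\mathscr U$, let
$q(\mu,v)$ be the upper or the lower limit of $(h(\mu_t^v)-h(\mu))/t$ as $t\to0$.
For $w\in\Xc$ the function $q(\cdot,w)$ is Borel, since $h(\mu_t^w)$ is
continuous in $(t,\mu)$. By Lemma~\ref{l:vel}(i),
$q(\mu,v)=\inf_{w\in\Xc}\bigl(q(\mu,w)+\norm{v-w}_\mu\bigr)$, so $q$ is Borel.
Hence the graph of $S$ is a Borel set, and $\partial_vu(\mu)$ is a Borel function
on it.

For $w\in\X^\infty$ the set $\{\mu:\dist(w,S(\mu))<r\}$ is the projection of a
Borel set. It is analytic, and so universally measurable. Thus
$\norm{\pr_{S(\mu)}w}^2$ is measurable in $\mu$, and by polarization $S$ is a
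measurable field. Finally, $\sca{G(\mu)}w$ is the derivative of $u$ at $\mu$ in
the direction $\pr_{S(\mu)}w$, which is measurable in $\mu$.
\end{proof}

\subsection{On almost exact sections}\label{ss:exact}

\begin{lem}\label{l:exact}
Let $u\in C(\Pw)$, $\omega\in\mathcal A$ and $\eps>0$ satisfy
\[
\Bigl|u(\gamma_1)-u(\gamma_0)-\int_\gamma\omega\Bigr|\le\eps
\qquad\text{for all }\gamma\in\Gamma .
\]
Then there is $g\in\Cyl$ with $\norm{g-u}_\infty\le2\eps$ and
$\sup_\mu\norm{\grad g(\mu)-\omega(\mu)}_\mu\le4\eps$.
\end{lem}

\begin{proof}
In this proof $\gamma$ ranges over $1$-Lipschitz curves on intervals $[0,\ell]$
with $\ell\ge0$. Extending $\gamma$ by a constant to $[0,\lceil\ell\rceil]$ and
cutting it into unit pieces, we get
$|u(\gamma_\ell)-u(\gamma_0)-\int_\gamma\omega|\le\eps(\ell+1)$. Therefore
\[
h(\mu):=\inf\Bigl\{u(\gamma_0)+\int_\gamma\omega+\eps\ell\ :\
\ell\ge0,\ \gamma_\ell=\mu\Bigr\}
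\]
satisfies $u-\eps\le h\le u$. By concatenating and reversing curves,
\begin{equation}\label{e:h}
\Bigl|h(\gamma_\ell)-h(\gamma_0)-\int_\gamma\omega\Bigr|\le\eps\ell
\qquad\text{for every }\gamma .
\end{equation}

Given $\mu_0$, freezing the coefficients of $\omega$ at $\mu_0$ gives
$f\in C^\infty(M)$ and $r>0$ such that $\norm{\omega(\mu)-\nabla f}_\mu\le\eps$
on the open ball $B_{2r}(\mu_0)$. Geodesics between points of $B_r(\mu_0)$ stay
in $B_{2r}(\mu_0)$. By~\eqref{e:h} and~\eqref{e:chain}, $h-f^\star$ is
$2\eps$-Lipschitz on $B_r(\mu_0)$.

Cover $\Pw$ by finitely many of the smaller balls, say $B_i$, with associated
functions $f_i$. The algebra $\Cyl$ is uniformly dense in $C(\Pw)$ and stable
under composition with smooth functions. Hence there is a partition of unity
$\chi_i\in\Cyl$ with $\chi_i\geq0$ supported in $B_i$. Let $\delta>0$. Extend
$(h-f_i^\star)|_{B_i}$ to a $2\eps$-Lipschitz function on $\Pw$ by McShane's
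formula, and apply Lemma~\ref{l:unif}. We obtain $g_i\in\Cyl$ with
$\Lip[g_i]\le2\eps$ and $|f_i^\star+g_i-h|\le\delta$ on $B_i$.

Set $g:=\sum_i\chi_i(f_i^\star+g_i)$. Then $|g-h|\le\delta$ and, as
$\sum_i\grad\chi_i=0$,
\[
\grad g-\omega=\sum_i\chi_i\,(\nabla f_i-\omega+\grad g_i)
+\sum_i(f_i^\star+g_i-h)\,\grad\chi_i .
\]
By~\eqref{e:lipcyl} this has norm at most $3\eps+\delta\sum_i\Lip[\chi_i]$ at
each point. It remains to take $\delta$ small.
\end{proof}

\subsection{On the field of differentiability directions}\label{ss:bundle}

Fix a Borel probability measure $\PP$ on $\Pw$.

\begin{defs}[Null sections]
Let $\pi$ be a plan. A measurable section $\eta(\mu)\in T_\mu$, defined at every
$\mu$, is \emph{$\pi$-null} if $\sca{\eta(\gamma_t)}{\dot\gamma_t}=0$ for
$\pi\otimes\mathrm dt$-a.e.\ $(\gamma,t)$. Let $Z_\pi\subset H_\PP$ be the set of
classes that have a $\pi$-null representative, and let $Z:=\bigcap_\pi Z_\pi$.
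\end{defs}

No relation between $\QQ_\pi$ and $\PP$ is required, and the representative may
depend on $\pi$. By Theorem~\ref{t:main}(3), the space $Z$ will turn out to be an
equi-Lipschitz analogue of the residual differentials of~\cite{FSS23}.

Each $Z_\pi$ is a linear space, stable under multiplication by bounded measurable
functions. It is also closed. Indeed, if $\pi$-null sections $\eta_n$ converge in
$H_\PP$, we may assume that they converge $\PP$-a.e. The section equal to
$\lim_n\eta_n(\mu)$ where this limit exists, and to $0$ elsewhere, is $\pi$-null
and represents the limit. The space $Z$ inherits these properties.

Choose sections $\zeta_k$ representing a dense sequence in $Z$, and define
\[
V(\mu):=\{v\in\X_\mu:\ \sca v{\zeta_k(\mu)}=0\text{ for all }k\},
\qquad \Pi:=\pr_{V(\cdot)} .
\]
This field is measurable, by the Gram--Schmidt procedure. It contains
$T_\mu^\perp$, so $\Pi$ acts on $H_\PP$ as an orthogonal projection. We claim
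that
\begin{equation}\label{e:Z}
Z=\{\xi\in H_\PP:\ \Pi\xi=0\}.
\end{equation}
The right-hand side is closed and contains each $\zeta_k$, hence it contains $Z$.
If one of its elements $\xi$ is orthogonal to $Z$, then $\xi\perp a\zeta_k$ for
all bounded measurable $a$ and all $k$. Thus $\xi(\mu)\in V(\mu)$ a.e., and
$\xi=\Pi\xi=0$. This proves~\eqref{e:Z}.

\subsection{Proof of Theorem~\ref{t:main}}

\begin{proof}[Proof of (1)]
Let $S$ and $G$ be given by Proposition~\ref{p:point} for $u$. For $w\in\Xc$, the
bounded section $w-\pr_Sw$ takes values in $S(\mu)^\perp\subset T_\mu$. It is
$\pi$-null for every $\pi$ by Proposition~\ref{p:point}(ii). By~\eqref{e:Z} it is
a.e.\ orthogonal to $V$. These countably many sections have values dense in
$S(\mu)^\perp$, so $V(\mu)\subset S(\mu)$ for a.e.\ $\mu$. Hence
\begin{equation}\label{e:DG}
\D u:=\Pi G
\end{equation}
has the required properties. Uniqueness is clear from~\eqref{e:diff}. It implies
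that $\D$ is linear and that $\D u=\Pi\grad u$ for $u\in\Cyl$.
\end{proof}

\begin{proof}[Proof of (3)]
\emph{Step 1: limits satisfy~\eqref{e:graph}.}
Let $u_n\in\Cyl$ be $1$-Lipschitz, with $u_n\to u$ uniformly and
$\grad u_n\to\xi$ in $H_\PP$. The two bounds in~\eqref{e:graph} are clear. Let
$G$ be associated with $u$, and fix a plan $\pi$. A subsequence of $(\grad u_n)$
converges weakly in $H_{\PP+\QQ_\pi}$ to some $\xi'$, and $\xi'=\xi$ $\PP$-a.e.
The operator
\[
J\colon H_{\PP+\QQ_\pi}\to L^2(\pi\otimes\mathrm dt),\qquad
J\eta(\gamma,t):=\sca{\eta(\gamma_t)}{\dot\gamma_t},
\]
is bounded. The functions $J\grad u_n=(u_n\circ\gamma)'$ converge weakly to
$(u\circ\gamma)'=JG$, since they are uniformly bounded and their integrals over
the sets $B\times[s,t]$, $B\subset\Gamma$ Borel, converge. So $J\xi'=JG$, that
is, $\xi'-G$ is $\pi$-null. As $\pi$ was arbitrary, $\xi-G\in Z$.
By~\eqref{e:Z} and~\eqref{e:DG}, $\Pi\xi=\D u$.

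\emph{Step 2: approximation along one plan.}
Conversely, let $(u,\xi)$ satisfy~\eqref{e:graph}, and let $G$ be associated with
$u$. Then $\xi-G\in Z$, and $\norm G\le1$ everywhere. Fix $\eps>0$ and set
\[
\mathcal C:=\{\omega\in\mathcal A_1:\norm{\omega-\xi}_{H_\PP}\le\eps\},\qquad
R_\omega(\gamma):=u(\gamma_1)-u(\gamma_0)-\int_\gamma\omega .
\]
We claim that
\begin{equation}\label{e:oneplan}
\inf_{\omega\in\mathcal C}\int|R_\omega|\dd\pi=0\qquad\text{for every plan }\pi .
\end{equation}
Let $\eta$ be a $\pi$-null representative of $\xi-G$. The set
$B:=\{\norm{G+\eta}\le1\}$ has full $\PP$-measure. So $\xi_\pi:=G+\one_B\eta$
represents $\xi$ and has norm at most $1$ everywhere. By
Proposition~\ref{p:point}(ii),
\[
u(\gamma_1)-u(\gamma_0)=\int_0^1\sca{\xi_\pi(\gamma_t)}{\dot\gamma_t}\dd t
\qquad\text{for $\pi$-a.e.\ }\gamma .
\]
Lemma~\ref{l:dense} gives $\omega_n\in\mathcal A_1$ converging to $\xi_\pi$ in
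$H_{\PP+\QQ_\pi}$. Then $\omega_n\in\mathcal C$ for large $n$, and
$\int|R_{\omega_n}|\dd\pi\le\int\norm{\omega_n-\xi_\pi}\dd\QQ_\pi\to0$.

\emph{Step 3: approximation along all curves.}
The set $\{R_\omega:\omega\in\mathcal C\}$ is a non-empty convex subset of
$C(\Gamma)$. If its closure did not contain $0$, the theorems of Hahn--Banach and
Riesz would give a finite signed measure $\sigma$ on $\Gamma$ with
$\int R_\omega\dd\sigma\ge1$ for all $\omega\in\mathcal C$. This
contradicts~\eqref{e:oneplan} for $\pi=|\sigma|/|\sigma|(\Gamma)$. Hence
$\norm{R_\omega}_\infty\le\eps$ for some $\omega\in\mathcal C$. By
Lemma~\ref{l:exact} and~\eqref{e:lipcyl} there is $g\in\Cyl$ with
\[
\norm{g-u}_\infty\le2\eps,\qquad\Lip[g]\le1+4\eps,\qquad
\norm{\grad g-\xi}_{H_\PP}\le5\eps .
\]
Divide $g$ by $1+4\eps$ and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of (2)]
By (3), the pairs satisfying~\eqref{e:graph} form a closed set. Those which also
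satisfy $\xi=\Pi\xi$ are exactly the pairs $(u,\D u)$ with $u\in\mathscr L$. So
$\mathscr L$ is complete. For $u\in\mathscr L$ and $w\in\Xc$ put
\[
a_u:=\sqrt{1-\norm{\D u}^2},\qquad
\tau_w^\pm(u):=\sca{\D u}w\pm a_u\norm{w-\Pi w}.
\]
Since $|a_u-a_{u'}|^2\le2\norm{\D u-\D u'}$ pointwise, the maps
$\tau^\pm_w\colon\mathscr L\to L^1(\PP)$ are continuous.

\emph{Step 1: open dense sets.}
For $k\ge1$ and $w\in\Xc$ define
\begin{align*}
O_k&:=\bigl\{u\in\mathscr L:\ \PP(\norm{\D u}=1)<1/k\bigr\},\\
O^\pm_{k,w}&:=\Bigl\{u\in\mathscr L:\
\Bigl\|\frac{u\circ\Psi^{w,t}-u}t-\tau^\pm_w(u)\Bigr\|_{L^1(\PP)}<\frac1k
\ \text{ for some }t\in(0,1/k)\Bigr\}.
\end{align*}
The function $u\mapsto\PP(\norm{\D u}=1)$ is upper semicontinuous by the
portmanteau theorem, so $O_k$ is open. It is dense since it contains $su$ for all
$u\in\mathscr L$ and $0<s<1$. The set $O^\pm_{k,w}$ is a union over $t$ of open
sets.

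To see that $O^\pm_{k,w}$ is dense, fix $u\in\mathscr L$. Let
$n_w:=(w-\Pi w)/\norm{w-\Pi w}$, with $n_w:=0$ where $w=\Pi w$, and let
$\xi:=\D u\pm a_un_w\in H_\PP$. Then $(u,\xi)$ satisfies~\eqref{e:graph}, and
$\sca\xi w=\tau_w^\pm(u)$. By (3) there are $u_n\in\Cyl\cap\mathscr L$ with
$u_n\to u$ uniformly and $\grad u_n\to\xi$ in $H_\PP$. Since
$\D u_n=\Pi\grad u_n\to\D u$, we have $u_n\to u$ in $\mathscr L$. Both
$\sca{\grad u_n}w$ and $\tau_w^\pm(u_n)$ tend to $\tau_w^\pm(u)$ in $L^1(\PP)$.
For fixed $n$, the difference quotients of $u_n$ tend to $\sca{\grad u_n}w$ in
$L^1(\PP)$ as $t\downarrow0$. Hence $u_n\in O^\pm_{k,w}$ for large $n$.

\emph{Step 2: the derivatives.}
By Baire's theorem the intersection of all these sets is a dense $G_\delta$. Let
$u$ belong to it. Then $a_u>0$ a.e. For each $w\in\Xc$ and each sign, the
difference quotients along some sequence $t_k\downarrow0$ converge to
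$\tau^\pm_w(u)$ in $L^1(\PP)$, hence a.e.\ along a subsequence. So for a.e.\
$\mu$ we have
\[
\overline\partial_vu(\mu)\ge\sca{\D u(\mu)}v+a_u(\mu)\dist(v,V(\mu)),\quad
\underline\partial_vu(\mu)\le\sca{\D u(\mu)}v-a_u(\mu)\dist(v,V(\mu))
\]
for all $v\in\Xc$. By Lemma~\ref{l:vel}(i) this extends to all $v\in\X_\mu$.

For the reverse inequalities, fix $\mu$ at which (1) holds and $a:=a_u(\mu)>0$.
Write $p:=\D u(\mu)$ and $\delta:=\dist(v,V(\mu))$, and let
$y:=\Pi v-(\delta/a)p\in V(\mu)$. Then $\norm{v-y}=\delta/a$. By
Lemma~\ref{l:vel}(i) and~\eqref{e:diff},
\[
\overline\partial_vu(\mu)\le\sca py+\norm{v-y}
=\sca pv+\frac\delta a\bigl(1-\norm p^2\bigr)=\sca pv+a\delta .
\]
The same estimate for $-u$ completes the proof of~\eqref{e:dini}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:char}}\label{ss:char}

\paragraph{Random diffeomorphisms}
Let $\Lambda$ be the product of the uniform probability measures on
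$[-1,1]^{\mathbb N}$. Choose $w_k\in\X^\infty$ with uniformly dense linear span,
and for $z\in[-1,1]^{\mathbb N}$ set
\[
b_z:=\sum_kz_kw_k,\qquad\phi_z(x):=\exp_xb_z(x),\qquad
\Phi(\mu,z):=(\phi_z)_\sharp\mu .
\]
Diffeomorphisms form an open subset of $C^1(M,M)$. We may thus rescale the $w_k$
so that $\sum_k\norm{w_k}_{C^1}$ is small enough for the following to hold for
all $z$: the map $\phi_z$ is a $2$-Lipschitz $C^1$-diffeomorphism, and $|b_z|$ is
less than half the injectivity radius. For a constant $C$ we then have
\begin{equation}\label{e:Philip}
W_2\bigl(\Phi(\mu,z),\Phi(\nu,z')\bigr)
\le2W_2(\mu,\nu)+C\sum_k|z_k-z_k'|\,\norm{w_k}_\infty .
\end{equation}
Define continuous vector fields $Y_{k,z}$ by
$Y_{k,z}(\phi_z(x)):=\mathrm d(\exp_x)_{b_z(x)}w_k(x)$. They are bounded
uniformly in $z$. For fixed $z$ they are the images of the $w_k$ under an
automorphism of the Banach space of continuous vector fields. So their span is
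dense in every $\X_\nu$. Differentiation under the integral sign gives
\begin{equation}\label{e:dz}
\partial_{z_k}u(\Phi(\mu,z))=\sca{\grad u(\Phi(\mu,z))}{Y_{k,z}},
\qquad u\in\Cyl .
\end{equation}

We shall use twice the closability of a partial derivative:
\begin{itemize}
\item[$(*)$] On the product of a probability space and a bounded interval, let
$F_n(y,s)$ be Lipschitz in $s$. If $F_n\to0$ in $L^2$ and $\partial_sF_n$
converges in $L^2$, then $\partial_sF_n\to0$.
\end{itemize}
This follows by integrating by parts against $a(y)\zeta(s)$, with $a$ bounded and
$\zeta\in C_c^\infty$.

\begin{lem}\label{l:random}
Let $\QQ_0$ be a Borel probability measure on $\Pw$, and let
$r\colon\Pw\to[0,1]$ be continuous. Set $\Phi_r(\mu,z):=\Phi(\mu,r(\mu)z)$ and
$\QQ^r:=(\Phi_r)_\sharp(\QQ_0\otimes\Lambda)$. If $u_n\in\Cyl$, $u_n\to0$ in
$L^2(\QQ^r)$ and $\grad u_n\to\xi$ in $H_{\QQ^r}$, then $\xi(\Phi_r(\mu,z))=0$
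for $\QQ_0\otimes\Lambda$-a.e.\ $(\mu,z)$ with $r(\mu)>0$.
\end{lem}

\begin{proof}
The functions $u_n\circ\Phi_r$ tend to $0$ in $L^2(\QQ_0\otimes\Lambda)$.
By~\eqref{e:dz}, their derivatives in $z_k$ tend in the same space to
$r(\mu)\sca{\xi(\Phi_r(\mu,z))}{Y_{k,r(\mu)z}}$. By $(*)$ this vanishes a.e., for
every $k$. The fields $Y_{k,r(\mu)z}$ have dense span, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:char}]
Clearly (a) implies (b), and (c) implies (a) by Theorem~\ref{t:main}(1). Assume
(b), and apply it to the function of Theorem~\ref{t:main}(2) and to a countable
$C^1$-dense set of functions $f$. We get $T_\mu\subset V(\mu)$ a.e., which gives
(c) because $T_\mu^\perp\subset V(\mu)$.

By Theorem~\ref{t:main}(3) with $u=0$, by~\eqref{e:Z} and by scaling, (d) says
that $Z$ has no non-zero bounded element. If $\xi\in Z$, then
$\xi/(1+\norm\xi)\in Z$. So (d) is equivalent to $Z=\{0\}$, that is, to (c).

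\emph{(e) implies (d).}
Let $u_n$ and $\xi$ be as in (d). The sequence $(\grad u_n)$ is bounded in
$H_\QQ$. By closability and Mazur's lemma its only weak limit point is $0$. Let
$\varrho:=\mathrm d\PP/\mathrm d\QQ$. For each $k$ the section
$\one_{\{\varrho\le k\}}\varrho\,\xi$ belongs to $H_\QQ$, so
\[
\int_{\{\varrho\le k\}}\norm\xi^2\dd\PP
=\lim_n\int\sca{\grad u_n}{\one_{\{\varrho\le k\}}\varrho\,\xi}\dd\QQ=0 .
\]

It remains to prove that $Z=\{0\}$ implies (e).

\emph{Step 1: one plan suffices.}
The open sets $H_\PP\setminus Z_\pi$ cover the separable metric space
$H_\PP\setminus\{0\}$. Choose a countable subcover, given by plans
$(\pi_i)_{i\ge1}$, and let $\pi:=\sum_i2^{-i}\pi_i$. A $\pi$-null section is
$\pi_i$-null for each $i$. Hence
\begin{equation}\label{e:Zpi}
Z_\pi=\{0\}.
\end{equation}
Let $\QQ_0:=\QQ_\pi$. If $\QQ_0(B)=0$, then $\one_B\nabla f$ is $\pi$-null for
every $f\in C^\infty(M)$, and so vanishes $\PP$-a.e. As $T_\mu\neq\{0\}$ for all
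$\mu$, this forces $\PP(B)=0$. Thus $\PP\ll\QQ_0$.

\emph{Step 2: the measure $\QQ$.}
Choose non-empty compact sets $K_j\subset\{\mathrm d\PP/\mathrm d\QQ_0>0\}$,
$j\geq1$, whose union has full $\PP$-measure. On each $K_j$ the measures $\PP$
and $\QQ_0$ have the same null sets. With the notation of Lemma~\ref{l:random},
set
\[
r_j:=\min\bigl(1,\dist(\cdot,K_j)\bigr),\qquad
\QQ:=\sum_{j\ge1}2^{-j}\QQ^{r_j}.
\]
Since $\Phi_{r_j}(\mu,z)=\mu$ for $\mu\in K_j$, we have
$\QQ_0|_{K_j}\le\QQ^{r_j}$. Therefore $\PP\ll\QQ$.

\emph{Step 3: closability.}
Let $u_n\in\Cyl$ with $u_n\to0$ in $L^2(\QQ)$ and $\grad u_n\to\xi$ in $H_\QQ$.
Fix $j$. We must show that $\xi=0$ $\QQ^{r_j}$-a.e. By Lemma~\ref{l:random} it is
enough to show that $\xi=0$ $\QQ_0$-a.e.\ on $K_j$.

For $\gamma\in\Gamma$ put $\gamma^z_t:=\Phi_{r_j}(\gamma_t,z)$ and
$F_n(\gamma,z,t):=u_n(\gamma_t^z)$. By~\eqref{e:Philip}, the curves $\gamma^z$
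are $L$-Lipschitz with $L$ independent of $\gamma$ and $z$. By~\eqref{e:chain},
\[
|\partial_t(F_n-F_m)|\le L\norm{\grad(u_n-u_m)(\gamma^z_t)} .
\]
The law of $\gamma_t^z$ under $\pi\otimes\Lambda\otimes\mathrm dt$ is
$\QQ^{r_j}$. So $F_n\to0$ and $(\partial_tF_n)$ is a Cauchy sequence in
$L^2(\pi\otimes\Lambda\otimes\mathrm dt)$. By $(*)$, $\partial_tF_n\to0$.

On the set $\{t:\gamma_t\in K_j\}$ the Lipschitz functions $F_n(\gamma,z,\cdot)$
and $u_n\circ\gamma$ agree. Hence their derivatives agree a.e.\ on it, and
\[
\one_{K_j}(\gamma_t)\sca{\grad u_n(\gamma_t)}{\dot\gamma_t}\longrightarrow0
\qquad\text{in }L^2(\pi\otimes\mathrm dt).
\]
As $\QQ_0|_{K_j}\le\QQ^{r_j}$, the same sequence converges to
$\one_{K_j}(\gamma_t)\sca{\xi(\gamma_t)}{\dot\gamma_t}$. So the bounded section
$\one_{K_j}\xi/(1+\norm\xi)$ is $\pi$-null. By~\eqref{e:Zpi}, $\xi=0$ $\PP$-a.e.\
on $K_j$, and thus $\QQ_0$-a.e.\ on $K_j$.
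\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:closable}]
By Theorem~\ref{t:char}, $V(\mu)=\X_\mu$ a.e. The pointwise assertions are
Theorem~\ref{t:main}(1) and Lemma~\ref{l:vel}(ii). The difference quotients are
bounded by $\Lip[u]\norm w_\infty$, so they converge in $L^p(\PP)$. Finally,
after rescaling $u$, Theorem~\ref{t:main}(3) gives $u_n\in\Cyl$ with $u_n\to u$
uniformly and $\grad u_n\to\D u$ in $H_\PP$.
\end{proof}

\paragraph{Intrinsic distances}
Let $\PP$ be closable, and write $\grad$ also for the closed gradient. For
$\mathscr A=\Cyl$ or $\mathscr A=\mathscr F_0$, set
\[
\mathsf d_{\mathscr A}(\mu,\nu):=\sup\bigl\{u(\mu)-u(\nu):\
u\in\mathscr A\cap C(\Pw),\ \norm{\grad u}\le1\ \PP\text{-a.e.}\bigr\}.
\]
The inequalities $\mathsf d_{\Cyl}\le W_2\le\mathsf d_{\mathscr F_0}$ are proved
in~\cite{DS20} for fully supported $\PP$, under the hypotheses recalled in
Remark~\ref{r:compare}. Both are equalities. The second is the analogue of a
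result of~\cite{RS99} on configuration spaces.

\begin{cor}
If $\PP$ is closable and has full support, then
$\mathsf d_{\Cyl}=W_2\le\mathsf d_{\mathscr F_0}$. If moreover {\rm(QI)} holds,
then $\mathsf d_{\mathscr F_0}=W_2$.
\end{cor}

\begin{proof}
By full support and~\eqref{e:lipcyl}, the competitors for $\mathsf d_{\Cyl}$ are
the $1$-Lipschitz cylinder functions. The first claim follows from
Lemma~\ref{l:unif} applied to $W_2(\cdot,\nu)$.

Assume (QI), and let $u\in\mathscr F_0\cap C(\Pw)$ have a gradient represented by
a section of norm at most $1$ everywhere. Choose $u_n\in\Cyl$ with $u_n\to u$
a.e.\ and $\sum_n\int g_n\dd\PP<\infty$, where
$g_n:=\norm{\grad u_n-\grad u}^2$. Fix $w\in\X^\infty$ and $t>0$. We have
$\int(g_n\circ\Psi^{w,s})R^w_{-s}\dd\PP=\int g_n\dd\PP$. So (QI) gives
$\int_0^tg_n(\Psi^{w,s}\mu)\dd s\to0$ for a.e.\ $\mu$, and also
$u_n\circ\Psi^{w,t}\to u\circ\Psi^{w,t}$ a.e. Integrating $\partial_wu_n$ along
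the flow and passing to the limit,
\begin{equation}\label{e:flow}
|u(\Psi^{w,t}\mu)-u(\mu)|\le\int_0^t\norm w_{\Psi^{w,s}\mu}\dd s
\end{equation}
for a.e.\ $\mu$. By continuity and full support this holds for every $\mu$.

Let $\mu_0$ and $\mu_1$ each be uniform on $n$ distinct points. An optimal
matching gives a geodesic $\mu_t=\frac1n\sum_i\delta_{x_i(t)}$, where the $x_i$
are geodesics in $M$. Two of them meet at only finitely many times, since
otherwise they would share position and velocity at some time and so coincide.
Near any time without collisions, the points move on disjoint embedded arcs or
are at rest. There $\mu_t$ follows the flow of some $w\in\X^\infty$ with
$\norm w_{\mu_t}=W_2(\mu_0,\mu_1)$. By~\eqref{e:flow} and continuity,
$|u(\mu_1)-u(\mu_0)|\le W_2(\mu_0,\mu_1)$. Such pairs are dense in
$\Pw\times\Pw$, so $u$ is $1$-Lipschitz.
\end{proof}

\section{Examples}\label{s:examples}

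\begin{ese}[Measures on Dirac masses]\label{x:dirac}
Let $\PP$ be the image of a probability measure $\sigma$ on $M$ under
$x\mapsto\delta_x$. Here $\X_{\delta_x}=T_xM$, and every Lipschitz $f$ on $M$ is
the restriction of the Lipschitz function $f^\star$. Parts (1) and (2) of
Theorem~\ref{t:main} then contain the theorem of~\cite{AM16} for real-valued
functions on $M$.

Now let $M=\mathbb S^1$, and let $\sigma$ be the normalized length on a compact
nowhere dense set $K$ of positive length. Then $\PP$ has the Rademacher property,
by Lebesgue's theorem. It is not closable. Indeed, covering $K$ by finitely many
disjoint short closed arcs, one finds smooth $f_n\to0$ uniformly with $f_n'=1$ on
$K$. So the Lipschitz bound in Theorem~\ref{t:char}(d) cannot be omitted.
\end{ese}

\begin{ese}[Random deformations]\label{x:random}
By Lemma~\ref{l:random} with $r\equiv1$, the measure
$\Phi_\sharp(\QQ_0\otimes\Lambda)$ is closable for every $\QQ_0$. Its support
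contains that of $\QQ_0$, by~\eqref{e:Philip}. Hence, on every $M$, each dense
Borel subset of $\Pw$ that is invariant under $C^1$-diffeomorphisms carries a
fully supported measure with the Rademacher property. This applies to the
absolutely continuous, the singular continuous and the purely atomic measures.
For $M=\mathbb S^1$, measures on these three classes were exhibited
in~\cite[\S5]{DS20}.
\end{ese}

\begin{ese}[Quasi-invariant measures]
Suppose only that $\PP\ll\Psi^{w,t}_\sharp\PP$ for all $t$ and all $w=\nabla f$.
For Lipschitz $u$, the Borel set
$B:=\{\overline\partial_wu\neq\underline\partial_wu\}$ meets each flow line in a
null set of times. As in~\cite{DS20}, Fubini's theorem gives
$\int_0^1\Psi^{w,t}_\sharp\PP(B)\dd t=0$, so $\PP(B)=0$. Thus condition (b) holds.
The Rademacher property follows without (IP) and without bounds on the densities.
\end{ese}

\begin{ese}[The Dirichlet--Ferguson measure]
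Let $\dim M\ge2$. The Dirichlet--Ferguson measure satisfies neither (IP) nor
(QI), but it is closable; see~\cite[\S5.4]{DS20} and~\cite{DS22}.
Corollary~\ref{c:closable} therefore applies to it.
\end{ese}

\section{Appendix}\label{s:appendix}

\subsection{On uniform approximation by cylinder functions}

On the torus, functions of measures can be regularized by truncating Fourier
series and mollifying the remaining coefficients, as in A.~Cecchin and
F.~Delarue~\cite{CD22}. We adapt this idea using the heat semigroup $P_s$ of $M$,
acting on measures.

Let $\mathsf m$ be the normalized volume. Let $(\varphi_k)_{k\ge1}$ be an
orthonormal basis of the mean-zero functions in $L^2(\mathsf m)$, with
$-\Delta\varphi_k=\lambda_k\varphi_k$ and $0<\lambda_1\le\lambda_2\le\cdots$.
Choose $\kappa\ge0$ with $\mathrm{Ric}\ge-\kappa$. By~\cite{vRS05},
\begin{equation}\label{e:heat}
W_2(P_s\mu,P_s\nu)\le e^{\kappa s}W_2(\mu,\nu),\qquad\mu,\nu\in\Pw .
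\end{equation}
As $s\downarrow0$, $P_s\mu\to\mu$ for each $\mu$. The convergence is uniform
by~\eqref{e:heat} and compactness. We also need that, for smooth probability
densities $\rho_0,\rho_1\ge1/2$,
\begin{equation}\label{e:L2}
W_2^2(\rho_0\mathsf m,\rho_1\mathsf m)
\le\frac2{\lambda_1}\norm{\rho_1-\rho_0}^2_{L^2(\mathsf m)} .
\end{equation}
This follows from Proposition~\ref{p:ce} with $\rho_t:=(1-t)\rho_0+t\rho_1$ and
$v_t:=\nabla f/\rho_t$, where $-\Delta f=\rho_1-\rho_0$.

\begin{proof}[Proof of Lemma~\ref{l:unif}]
Let $u$ be $L$-Lipschitz, and fix $s,\theta\in(0,1)$. The density of $P_s\mu$ is
$1+\sum_ke^{-\lambda_ks}\varphi_k^\star(\mu)\varphi_k$. By elliptic estimates,
$\norm{\varphi_k}_{C^1}$ grows at most polynomially in $\lambda_k$. By Weyl's law
we can therefore fix $n$ with
$\sum_{k>n}e^{-\lambda_ks}\norm{\varphi_k}_{C^1}^2\le\theta/4$. The tail
$r^\mu:=\sum_{k>n}e^{-\lambda_ks}\varphi_k^\star(\mu)\varphi_k$ then satisfies
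\[
\norm{r^\mu}_\infty\le\theta/4,\qquad
\norm{r^\mu-r^\nu}_\infty\le(\theta/4)\,W_2(\mu,\nu).
\]
Let $U:=\{z\in\R^n:\norm{\sum_{k\le n}z_k\varphi_k}_\infty<\theta/4\}$ and
$c_k(\mu):=(1-\theta)e^{-\lambda_ks}\varphi_k^\star(\mu)$. For $z\in U$ set
\[
A_z\mu:=\Bigl(1+\sum_{k\le n}\bigl(c_k(\mu)+z_k\bigr)\varphi_k\Bigr)\mathsf m .
\]
Then $A_z\mu=(1-\theta)P_s\mu+\theta\rho_z^\mu\,\mathsf m$, where
\[
\rho_z^\mu:=1+\frac1\theta\Bigl(\sum_{k\le n}z_k\varphi_k-(1-\theta)r^\mu\Bigr)
\ge\frac12
\]
is a smooth probability density. So $A_z\mu\in\Pw$. The joint convexity of
$W_2^2$, together with~\eqref{e:heat} and~\eqref{e:L2}, gives
\[
W_2(A_z\mu,A_z\nu)\le\beta\,W_2(\mu,\nu),\qquad
W_2(A_z\mu,P_s\mu)\le\sqrt\theta\,\diam M,
\]
with $\beta^2:=e^{2\kappa s}+\theta/(8\lambda_1)$.

Let $\chi\in C_c^\infty(U)$ be a probability density, and put
\[
\tilde u(\mu):=\beta^{-1}\int u(A_z\mu)\,\chi(z)\dd z .
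\]
This function is $L$-Lipschitz, and it tends to $u$ uniformly as
$s,\theta\downarrow0$. For $a\in\R^n$, let
$F_0(a):=u\bigl((1+\sum_{k\le n}a_k\varphi_k)\mathsf m\bigr)$ if the density is
non-negative, and $F_0(a):=0$ otherwise. Since $F_0$ is bounded and Borel, the
function $F(a):=\beta^{-1}\int F_0(a+z)\chi(z)\dd z$ is smooth. Hence
$\tilde u=F(c_1,\dots,c_n)\in\Cyl$.
\end{proof}

\end{document}
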